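# Convex Reeb Flows with Few Periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Reeb flows on strongly convex hypersurfaces in $\mathbb R^{2n}$ under a finiteness condition on the periods of closed orbits, rather than on the orbits themselves. The main theorem asserts that the flow is periodic if and only if its set of periods is periodic. In particular, if all prime closed orbits have the same period, then every orbit is closed. This was known in dimension three. We also extend the one-dimensionality of filtered homology, established by Çineli, Ginzburg and Gürel for flows with finitely many closed orbits, to convex flows with finitely many non-resonant prime periods. The orbits need not be isolated or non-degenerate. The proofs rest on a description of the bars of maximal length in the barcode of Clarke's functional.

## 1. Introduction and main results

### 1.1. Introduction

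A Reeb flow on the boundary of a star-shaped domain in $\mathbb R^{2n}$ is expected to have at least $n$ prime closed orbits. After the work of Long and Zhu [LZ] and many others, Çineli, Ginzburg and Gürel proved this for all dynamically convex flows [CGG1]. Their central result is that such a flow, if it has finitely many prime closed orbits, has one-dimensional filtered symplectic homology at every positive action. The method is developed further in [CGG2, CGG3].

Here we count periods instead of orbits. Recall that a flow is *Besse* if all its orbits are closed, and *Zoll* if, in addition, they have the same prime period.

**Question.** Let the closed orbits of a Reeb flow on the standard sphere have finitely many prime periods.

- **(Q-Z)** If there is only one prime period, is the flow Zoll?
- **(Q-B)** If the prime periods are commensurable, is the flow Besse?

These questions are stronger than the existence problem for a second closed orbit. Indeed, a flow with a single prime closed orbit would be a counterexample to both.

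In dimension three, Cristofaro-Gardiner and Mazzucchelli answered both questions affirmatively for all closed connected contact manifolds [CM]; see also [MS] for geodesic flows on $S^2$. Their proof uses the volume property of embedded contact homology, for which no higher-dimensional substitute is known.

In all dimensions, Ginzburg, Gürel and Mazzucchelli showed that a convex flow is Besse exactly when $n$ consecutive Ekeland–Hofer spectral invariants coincide [GGM]. That criterion requires knowing how many invariants take a given value, which is not visible in the set of periods. To my knowledge, both questions have remained open for convex hypersurfaces when $n\ge3$.

We answer them affirmatively for strongly convex hypersurfaces. The argument of [CGG1] does not apply directly. It uses index recurrence for all prime orbits at once, whereas we allow arbitrary compact families of orbits with varying linearizations. We use recurrence for a single shortest orbit instead.

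The reduction to one orbit works as follows. Attaching a shortest closed orbit $x$, of period $a$, to a loop shows that no homology class of Clarke's functional survives for an action interval longer than $a$. This is the counterpart of the boundary depth bound from [GS], combined with the identification of the capacity in [AK, Ir]. We analyze the case of equality. A class surviving for exactly $a$ must be born and must die at two consecutive iterates of $x$, and this holds for *every* shortest orbit $x$.

The Smith inequality, used as in [CGG1], then shows that all sublevel sets are homology spheres. (For flows already known to be Besse, compare [MR].) It follows that the shortest orbits fill a submanifold which is a homology sphere. Chern–Weil theory selects one of these orbits to which index recurrence can be applied without loss.

Our results fall short of the multiplicity conjecture for general star-shaped domains, on which we make no progress: convexity is used throughout. We also do not know whether, as in dimension three, commensurability of the periods alone implies the Besse property.

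In Section 1.2 we state the results. Sections 2 and 3 collect the facts we need about Clarke's functional and the index. The theorems are proved in Section 4.

### 1.2. Main results

Let $M\subset\mathbb R^{2n}$, $n\ge2$, be a smooth closed hypersurface enclosing the origin. We assume that $M$ is *strongly convex*, i.e., its second fundamental form is positive definite. Denote the Reeb flow by $\varphi^t$ and set

$$\mathcal S=\{t\in\mathbb R\mid \varphi^t \text{ has a fixed point in }M\}.$$

Thus $\mathcal S$ consists of zero and of the periods of all closed orbits, prime or iterated, taken with both signs. Let $a$ be its least positive element. A closed orbit of period $a$ is called a *systole*, and $\mathrm{Sys}\subset M$ is the union of the systoles.

**Theorem A (Periodicity).** *The following conditions are equivalent:*

1. *the flow is Besse;*
2. *there are finitely many prime periods, and they are commensurable;*
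3. *$\mathcal S+C=\mathcal S$ for some $C>0$.*

The content of the theorem is the implication (3)$\Rightarrow$(1). For instance, the flow is Besse whenever all periods are multiples of the shortest one.

**Corollary B.** *The flow is Zoll if and only if all its prime closed orbits have the same period. A flow which is not Besse has either two incommensurable periods or infinitely many distinct prime periods.*

The next two theorems concern the sublevel sets $X^t$ of Clarke's functional, defined in Section 2.1. Their reduced homology plays the role of filtered symplectic homology; cf. [AK].

Suppose that
$$\mathcal S=b_1\mathbb Z\cup\dots\cup b_r\mathbb Z,\qquad b_j>0,\tag{1.1}$$
as is the case when there are finitely many prime periods. We call $\mathcal S$ *non-resonant* if no non-trivial combination of the irrational numbers among the $a/b_j$, with non-negative integer coefficients, is rational. This condition holds automatically when the $b_j$ fall into at most two commensurability classes.

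**Theorem C.** *Assume that $\mathcal S$ has the form (1.1) and is non-resonant.*

- **(C1)** *For every $t>a$ outside $\mathcal S$ and every field, $X^t$ has the homology of an odd-dimensional sphere.*
- **(C2)** *The set $\mathrm{Sys}$ is a closed submanifold of $M$ with the homology of a sphere. For some systole, the eigenvalue $1$ of the linearized flow over one period is semisimple.*

Part (C1) is an analogue of [CGG1, Thm. C]. Neither statement contains the other: that theorem covers dynamically convex flows and resonant periods, while ours allows infinitely many orbits.

Both results are derived from a theorem that involves no finiteness assumption. Let $x$ be a systole. Denote by $\Phi(s)\in\mathrm{Sp}(2n)$ the linearization along $x$ of the flow of the two-homogeneous Hamiltonian of $M$, and set

$$N(s)=\dim\ker(\Phi(s)-I).$$

We call $s>0$ a *conjugate time* if $N(s)>0$. An integer $k\ge1$ is *admissible* for $x$ if $N(ka)=N(a)$. This holds when $k$ is coprime to the orders of the roots of unity among the eigenvalues of $\Phi(a)$.

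**Theorem D (Gaps).** *Assume that the interval $I=(ka,(k+1)a)$, $k\ge1$, contains no period. Then the following statements hold for every systole $x$.*

- **(D1)** *There is no conjugate time in $I$.*
- **(D2)** *For $t\in I$ and every field, $X^t$ has the homology of a sphere of odd dimension*
$$\sum_{0<s\le ka}N(s)-1 .$$
- **(D3)** *If $k$ is admissible for $x$, then near $x(0)$ the set $\mathrm{Sys}$ is a submanifold, with tangent space $\ker(\Phi(a)-I)\cap T_{x(0)}M$ at $x(0)$.*

Read contrapositively, (D1) is an existence theorem. Every conjugate time of a systole in $(ka,(k+1)a)$ forces a closed orbit with period in the same interval.

## 2. Clarke's functional and its sublevel sets

### 2.1. Conventions and notation

Identify $\mathbb R^{2n}$ with $\mathbb C^n$, let $J$ be multiplication by $i$, and set $\omega(u,v)=\langle Ju,v\rangle$ and $\lambda=\frac12\omega(z,\cdot)$. Let $H$ be the positively two-homogeneous function with $H^{-1}(1)=M$. Then $\varphi^t$ is the flow of $J\nabla H$. The Legendre transform $G$ of $H$ is two-homogeneous, uniformly convex, and smooth away from the origin.

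Let $E$ be the space of $H^1$-loops $w\colon\mathbb R/\mathbb Z\to\mathbb R^{2n}$ with zero mean. Such a loop is determined by its derivative. Set

$$A(w)=\frac12\int_0^1\langle Jw,\dot w\rangle\,ds,\qquad B(w)=\int_0^1G(-J\dot w)\,ds,$$

$$X=\{A=1\},\qquad X^t=\{w\in X\mid B(w)<t\}.$$

The circle acts on $X$ by time shift, with finite stabilizers.

We recall Clarke's principle [Cl, EH, Ek]. For $t>0$ and $z\in M$ with $\varphi^t(z)=z$, let $[z,t]\in X$ be the loop $s\mapsto t^{-1/2}\varphi^{ts}(z)$ with its mean subtracted. The map $z\mapsto[z,t]$ is an equivariant homeomorphism from $\mathrm{Fix}(\varphi^t|_M)$ onto the set of critical points of $B|_X$ with value $t$. The minimum of $B|_X$ is $a$. For $w=[z,t]$ we have

$$\nabla G(-J\dot w(s))=t^{1/2}\varphi^{ts}(z).\tag{2.1}$$

In particular, the derivative of a critical loop is continuous and nowhere zero. For a systole $x$ we write $x_k=[x(0),ka]$.

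### 2.2. A finite-dimensional model

The following reduction is standard; cf. [EH, Ek, AK]. Fix $T$ larger than all action levels under consideration. Write $E=E_0\oplus E_1$, where $E_0$ is spanned by the Fourier modes of frequency at most $L$ in absolute value and $E_1$ by the remaining ones. When $L$ is large, $B-tA$ is uniformly convex along $E_1$ for all $t\in[0,T]$. Put

$$\psi_t(\xi)=\min_{\eta\in E_1}(B-tA)(\xi+\eta),\qquad S^t=\{\xi\in E_0\mid |\xi|=1,\ \psi_t(\xi)<0\}.$$

At a zero of $\psi_t(\xi)$ with $\xi\neq0$, we have $\partial_t\psi_t=-A<0$. Hence the equation $\psi_t(\xi)=0$ defines a $C^1$-function $t=\tau(\xi)$ on $S^T$. We have $S^t=\{\tau<t\}$, and $\{\tau\le t\}$ is compact for $t<T$.

Let $\iota(\xi)\in X$ be the minimizer defining $\psi_{\tau(\xi)}(\xi)$, rescaled so that $A=1$. Let $\pi\colon X^T\to S^T$ be the projection to $E_0$ followed by normalization. These maps are equivariant and have the following properties.

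**(R1)** We have $\pi\iota=\mathrm{id}$, $B\circ\iota=\tau$ and $\tau\circ\pi\le B$. Equality in the last relation holds only on the image of $\iota$. Fiberwise convexity shows that $\pi\colon X^t\to S^t$ is an equivariant homotopy equivalence for all $t\le T$.

**(R2)** The map $\iota$ identifies the critical points of $\tau$ with those of $B|_{X^T}$. Near a critical point, $\tau$ is smooth, and its Hessian has the same index and nullity as the second variation of $B|_X$.

To see the smoothness, note that a fiberwise minimizer satisfies $-J\dot w=\nabla H(tw+\zeta)$ for a trigonometric polynomial $\zeta$ of degree at most $L$. Thus it depends continuously on the data in the $C^1$-topology. Near a critical point $\dot w$ is nowhere zero, so the implicit function theorem applies in $C^1$. This also shows that $\iota$ is smooth there as a map to $C^1$-loops.

By the splitting lemma [GM], near a critical point with value $t$, index $i$ and nullity $\nu$ there are coordinates in which

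$$\tau=t-|z^-|^2+|z^+|^2+f(z^0),\qquad z^-\in\mathbb R^i,\quad z^0\in\mathbb R^\nu,\quad f(0)=0.\tag{2.2}$$

The coordinates can be chosen equivariant under the stabilizer of the point. The critical point need not be isolated.

### 2.3. Three topological facts

**(T1) Euler characteristic.** For $t\notin\mathcal S$, the space $X^t$ has finite-dimensional homology and $\chi(X^t)=0$. Indeed, $\{\tau\le t\}$ is a compact manifold with boundary on which the circle acts without fixed points.

**(T2) Smith inequality.** For a prime $p$, the loops in $X^{pt}$ fixed by $\mathbb Z/p$ are the rescaled $p$-fold iterates of the loops in $X^t$. Applying Smith theory [Br1, Ch. III] to $S^{pt}$, we obtain

$$\dim H_*(X^t;\mathbb F_p)\le\dim H_*(X^{pt};\mathbb F_p).$$

**(T3) Fadell–Rabinowitz index.** Let $u$ be the generator of $H^2(BS^1;\mathbb Q)$. For a circle space $Y$, let $\operatorname{ind}Y$ be the least $j$ such that $u^j=0$ in $H^*_{S^1}(Y;\mathbb Q)$; for compact sets we use Čech cohomology. The index is finite for $X^t$ and for compact invariant subsets of $X$. By the Gysin sequence,

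$$\operatorname{ind}Y=j\ge1\quad\Longrightarrow\quad H^{2j-1}(Y;\mathbb Q)\ne0.\tag{2.3}$$

In particular, if $X^t$ is a rational homology $(2j-1)$-sphere, its index is $j$. If $c$ is the only critical value in $[t,t']$, with $t<c<t'$, and $Z$ is the critical set at level $c$, then

$$\operatorname{ind}X^{t'}\le\operatorname{ind}X^t+\operatorname{ind}Z;\tag{2.4}$$

see [FR, EH].

## 3. The index and index recurrence

Let $x$ be a systole. By Ekeland's index theorem [Ek, Ch. I, §4], the Morse index and the nullity of $x_k$ are

$$i_k=\sum_{0<s<ka}N(s),\qquad \nu_k=N(ka)-1.\tag{3.1}$$

The null space is identified with $\ker(\Phi(a)^k-I)\cap T_{x(0)}M$, and the generator of the stabilizer $\mathbb Z/k$ acts on it as $\Phi(a)$. The correction $-1$ in (3.1) removes the radial direction. Since $x_1$ is a minimum, $i_1=0$. It follows from (3.1) that

$$i_{k+1}-1\ge i_k+\nu_k,\tag{3.2}$$

with equality exactly when there is no conjugate time in $(ka,(k+1)a)$.

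Regard $\Phi|_{[0,a]}$ as an element of $\widetilde{\mathrm{Sp}}(2n)$. Denote by $\mu_-$ and $\mu_+$ the lower and upper semicontinuous extensions of the Conley–Zehnder index. Since $\Phi$ is generated by a positive definite Hamiltonian,

$$\mu_-(\Phi^k)=n+\sum_{0<s<ka}N(s),\qquad \mu_+(\Phi^k)=n+\sum_{0<s\le ka}N(s);\tag{3.3}$$

see [Lo]. In particular, $\mu_-(\Phi)=n$ and the mean index of $\Phi$ is positive.

We need the following special case of the index recurrence theorem [CGG1, Thm. 3.3]. See also [GG, Thm. 5.2] and the common index jump theorem of [LZ].

**Theorem 3.1.** *Let $\Psi\in\widetilde{\mathrm{Sp}}(2n)$ have positive mean index, and assume that the eigenvalue $1$ of its end-point is semisimple. Then for every $q\in\mathbb N$ there are arbitrarily large $k\in q\mathbb N$ and integers $d$ such that*

$$\mu_-(\Psi^{k+1})=d+\mu_-(\Psi),\qquad \mu_+(\Psi^{k-1})=d-\mu_-(\Psi).$$

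Without semisimplicity, the second formula acquires a correction coming from the Jordan blocks. This is why (C2) is needed.

## 4. Proofs of the main results

We first derive Theorem A from Theorems C and D, then Theorem C from Theorem D, and finally prove Theorem D.

### 4.1. Proofs of Theorem A and Corollary B

By Wadsley's theorem [Wa], the orbits of a Besse flow have a common period. Every prime period divides it and is at least $a$. Hence (1) implies (2). It is clear that (2) implies (3).

Assume (3). For every positive $b\in\mathcal S$, the group $b\mathbb Z+C\mathbb Z$ is contained in $\mathcal S$. Since $\mathcal S\cap(-a,a)=\{0\}$, this group equals $b'\mathbb Z$, where $b'\ge a$ and $C/b'\in\mathbb N$. Thus $\mathcal S$ has the form (1.1) with commensurable $b_j$, and Theorem C applies. Taking $b=a$, we also see that $C=qa$ for some $q\in\mathbb N$. By periodicity, for every $k\in q\mathbb N$, neither

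$$I_-=((k-1)a,ka)\quad\text{nor}\quad I_+=(ka,(k+1)a)$$

contains a period.

Let $x$ be the systole provided by (C2). Choose $k\ge2$ in $q\mathbb N$ and $d$ as in Theorem 3.1, applied to $\Phi$. By (3.3),

$$\sum_{0<s<(k+1)a}N(s)=d,\qquad \sum_{0<s\le(k-1)a}N(s)=d-2n.$$

By (D1) and (D2), the space $X^t$ is a rational homology sphere of dimension $d-1$ for $t\in I_+$, and of dimension $d-2n-1$ for $t\in I_-$. The Fadell–Rabinowitz index therefore increases by $n$ at the level $ka$.

We conclude as in [GGM]. By (2.4), the set $Z=\mathrm{Fix}(\varphi^{ka}|_M)$ has index at least $n$. By (2.3), it has non-zero Čech cohomology in some degree greater than or equal to $2n-1$. This is impossible for a proper closed subset of $M\cong S^{2n-1}$. Hence $Z=M$ and the flow is Besse.

Corollary B follows from the implication (2)$\Rightarrow$(1). $\square$

### 4.2. Proof of Theorem C

We begin by finding gaps in the spectrum.

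**Lemma 4.1.** *In the setting of Theorem C, let $q\in\mathbb N$. Each of the following two conditions holds for an infinite sequence of $k\in q\mathbb N$ with bounded differences:*

- *the interval $(ka,(k+1)a)$ contains no period;*
- *the interval $((k-1)a,ka)$ contains no period.*

*Proof.* Set $\alpha_j=a/b_j\in(0,1]$. The first interval contains a multiple of $b_j$ if and only if $(k\alpha_j,(k+1)\alpha_j)$ contains an integer. A similar statement holds for the second interval.

Replacing $q$ by a multiple, we may assume that $q\alpha_j\in\mathbb Z$ whenever $\alpha_j$ is rational. Such $j$ then impose no condition. If all $\alpha_j$ are rational, the proof is complete.

Otherwise, let $\alpha\in\mathbb R^l$ be the vector formed by the irrational $\alpha_j$, and let $\Gamma\subset\mathbb R^l/\mathbb Z^l$ be the closure of $q\alpha\mathbb Z$. By Kronecker's theorem, the Lie algebra of $\Gamma$ is the annihilator of the space spanned by the integer vectors $m$ with $m\cdot\alpha\in\mathbb Q$. By non-resonance, this rational space contains no non-zero vector with non-negative entries. By Gordan's theorem of the alternative, its annihilator contains a vector with all entries positive.

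Consequently, the points of $\Gamma$ whose coordinates are all small and positive form a non-empty open subset of $\Gamma$. Translation by $q\alpha$ is minimal on $\Gamma$, so $k\alpha$ visits this subset with bounded gaps. For such $k$, we have $0<\{k\alpha_j\}<1-\alpha_j$ for every irrational $\alpha_j$, which gives the first condition. Small negative coordinates give the second. $\square$

*Proof of (C1).* Let $t>a$ lie outside $\mathcal S$, and choose an open interval $U\ni t$ disjoint from $\mathcal S$. Fix a prime $p$. For large $m$, the interval $p^mU$ is long enough to meet one of the gaps given by Lemma 4.1. Choose $t'\in U$ with $p^mt'$ in that gap. By (T2) and (D2),

$$\dim H_*(X^t;\mathbb F_p)=\dim H_*(X^{t'};\mathbb F_p)\le\dim H_*(X^{p^mt'};\mathbb F_p)=2.$$

The universal coefficient theorem gives the same bound over $\mathbb Q$, and hence over every field. Since $X^t$ is non-empty and has zero Euler characteristic, it has the homology of an odd-dimensional sphere.

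*Proof of (C2).* Given a systole $x$, let $q$ be divisible by the orders of all roots of unity among the eigenvalues of $\Phi(a)$. By Lemma 4.1, there is $k\ge2$ in $q\mathbb N$ such that $((k-1)a,ka)$ contains no period. The integer $k-1$ is admissible for $x$, so (D3) applies. As $x$ and its initial point are arbitrary, $\mathrm{Sys}$ is a closed submanifold, and

$$T_{x(0)}\mathrm{Sys}=\ker(\Phi(a)-I)\cap T_{x(0)}M\tag{4.1}$$

for every systole. Thus the minimum of $\tau$ is Morse–Bott, and $X^{a+\epsilon}\simeq\mathrm{Sys}$ for small $\epsilon>0$. By (C1), $\mathrm{Sys}$ is a homology sphere. Let $2l-1$ be its dimension.

The flow induces a free circle action on $\mathrm{Sys}$ with connection form $\lambda/a$. The real Euler class $e$ of this action is therefore represented by $\pm d\lambda/a$. By the Gysin sequence, $e^{l-1}\ne0$. Hence $\lambda\wedge(d\lambda)^{l-1}$, restricted to $\mathrm{Sys}$, is non-zero at some point $z$.

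Let $x$ be the systole with $x(0)=z$. By homogeneity, $\Phi(a)z=z$. Together with (4.1), this gives

$$\ker(\Phi(a)-I)=\mathbb Rz\oplus T_z\mathrm{Sys}.$$

Since $\omega(z,\cdot)=2\lambda$, the form $\omega^l$ is non-zero on this $2l$-dimensional space. Thus the kernel is a symplectic subspace. Its symplectic complement is invariant under $\Phi(a)$ and contains no non-zero fixed vector. It follows that the eigenvalue $1$ is semisimple. $\square$

### 4.3. Proof of Theorem D

Set $t=ka$ and $t'=(k+1)a$, and take $T>2t'$ in Section 2.2. Fix a systole $x$ and a coefficient field. Let

$$y=\pi(x_k),\qquad y'=\pi(x_{k+1}).$$

There are no critical values in $(t,t')$. Therefore the inclusion $S^{t+\eta}\to S^{t'}$ is a homotopy equivalence for all $\eta\in(0,a]$. It suffices to study the reduced homology of $S^{t'}$.

**Step 1: Attaching the systole.** We define a homotopy $h\colon X\times[0,2]\to X$ from the identity to a constant map.

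- For $u\in[0,1]$, the loop $h(w,u)$ traverses $w$ in time $1-ua/t'$ and then pauses.
- For $u\in[1,2]$, put $\theta=(u-1)\pi/2$. The loop $h(w,u)$ traverses $(\cos\theta)\,w$ in time $t/t'$, and then a translate of $(\sin\theta)\,x_1$ in time $a/t'$.

In both cases we subtract the mean. The map $h$ is continuous in $H^1$. The functional $A$ is invariant under translation and reparametrization, and is additive under concatenation of loops. Hence $h$ takes values in $X$. By homogeneity of $G$,

$$B(h(w,u))=\begin{cases}\dfrac{B(w)}{1-ua/t'},&u\le1,\\[3mm] t'\Big(\dfrac{B(w)}{t}\cos^2\theta+\sin^2\theta\Big),&u\ge1.\end{cases}$$

In particular, $B(h(w,u))\le t'$ whenever $B(w)\le t$.

*Claim. If $B(w)\le t$ and $h(w,u)$ is a critical point with value $t'$, then $w=x_k$ and $h(w,u)=x_{k+1}$.*

A critical loop has no pause, and $h(w,0)=w$ has value less than $t'$. Hence $1<u<2$. Write $h(w,u)=[z,t']$. On the last time interval, this loop is a positive multiple of a translate of $x_1$. By (2.1), on that interval $\varphi^{t's}(z)$ is a positive multiple of

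$$\varphi^{t's-t}(x(0))=\varphi^{t's}(x(0)).$$

Both points lie on $M$, so they coincide. Therefore $z=x(0)$ and $h(w,u)=x_{k+1}$. On the first time interval we now see that $w$ is a positive multiple of $x_k$. Since $A(w)=1$, we have $w=x_k$. This proves the claim.

Let $g$ be the time-one map of a negative pseudo-gradient flow of $\tau$ on $S^T$. We choose the flow to fix the critical points and to decrease $\tau$ strictly at all other points. For $\xi$ near the compact set $Q=\{\tau\le t\}$, define

$$F(\xi,u)=g\big(\pi\,h(\iota(\xi),u)\big).$$

Then $F(\cdot,0)=g$, and $F(\cdot,2)$ is constant. Moreover,

$$F(Q\times[0,2])\subset S^{t'}\cup\{y'\},\qquad F\big((Q\setminus\{y\})\times[0,2]\big)\subset S^{t'}.\tag{4.2}$$

Indeed, suppose that $\xi\in Q$ and $\tau(F(\xi,u))\ge t'$. Then $\pi h(\iota(\xi),u)$ is a critical point of $\tau$ with value $t'$. By (R1) and (R2), $h(\iota(\xi),u)$ is itself a critical point with that value, and the claim applies.

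For the next two steps, fix a non-zero class $v\in\widetilde H_m(S^{t'})$. It can be represented by a cycle in $S^{t+\eta}$ for every $\eta>0$. Applying $g$ to such a cycle does not change its class in $S^{t'}$.

**Step 2: The lower bound $m\ge i_{k+1}-1$.** Let $U=D^-\times D^+\times D^0$ be a product of open balls in the coordinates (2.2) centered at $y'$. Take $D^0$ so small that $\sup|f|$ is less than the squared radius of $D^-$.

By (4.2) and compactness, $F$ maps $S^{t+\eta}\times[0,2]$ into the open set $S^{t'}\cup U$ when $\eta$ is small. Thus $v$ vanishes in $S^{t'}\cup U$. By the exact sequence of the pair and excision,

$$H_{m+1}(U,U\cap S^{t'})\ne0.$$

Contracting $z^+$ and then moving $z^-$ radially identifies this homology with that of the product of pairs

$$(D^-,D^-\setminus\{0\})\times(D^0,\{f<0\}).$$

The latter vanishes in degrees below $\dim D^-=i_{k+1}$. This proves the bound.

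**Step 3: The upper bound $m\le i_k+\nu_k$.** Now use the coordinates (2.2) centered at $y$, chosen $\mathbb Z/k$-equivariant. Set $\zeta=(z^-,z^0)\in\mathbb R^{i_k+\nu_k}$. Choose a small $\rho'>0$, and then $\rho>0$ so small that

$$|z^-|^2+|f(z^0)|<\rho'^2/2\quad\text{for } |\zeta|\le2\rho.$$

Let $K=\{|\zeta|\le\rho,\ |z^+|\le\rho'\}$.

The compact set $Q\setminus\operatorname{int}K$ does not contain $y$. By (4.2) and compactness, $F$ maps $(S^{t+\eta}\setminus K)\times[0,2]$ into $S^{t'}$ when $\eta$ is small. Hence $v$ cannot be represented in $S^{t+\eta}\setminus K$, and

$$H_m(S^{t+\eta},S^{t+\eta}\setminus K)\ne0\quad\text{for all small }\eta>0.$$

Let $\eta<\rho'^2/2$. Over $\{|\zeta|<2\rho\}$, the part of $S^{t+\eta}$ in the chart fibers over the open set

$$O_\eta=\{|\zeta|<2\rho,\ f(z^0)-|z^-|^2<\eta\}\subset\mathbb R^{i_k+\nu_k}.$$

The fibers are balls contained in $\{|z^+|<\rho'\}$. Set $D=\{|\zeta|\le\rho\}$. By excision and contraction of the fibers,

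$$H_m(O_\eta,O_\eta\setminus D)\ne0.\tag{4.3}$$

Since $O_\eta$ is a manifold of dimension $i_k+\nu_k$, the bound follows.

**Step 4: Proofs of (D1) and (D2).** By Steps 2 and 3 and (3.2), the degree of any non-zero reduced class satisfies

$$i_{k+1}-1\le m\le i_k+\nu_k\le i_{k+1}-1.$$

The space $S^{t'}$ is non-empty and has zero Euler characteristic by (T1), so such a class exists. All three inequalities are therefore equalities. By the equality case of (3.2), this proves (D1).

The reduced homology is concentrated in the single degree

$$m=i_k+\nu_k=\sum_{0<s\le ka}N(s)-1.$$

The identity $1+(-1)^m\dim\widetilde H_m(S^{t'})=0$ now shows that $m$ is odd and that this homology is one-dimensional. This proves (D2).

**Step 5: Proof of (D3).** We now know that (4.3) holds in the top degree $m=\dim O_\eta$. In this degree, the group in (4.3) is the space of compactly supported sections of the orientation sheaf over $O_\eta\cap D$; see [Br2, Ch. VI, §7]. Hence $O_\eta\cap D$ contains a non-empty subset which is compact and relatively open. Such a subset is both open and closed in the connected set $D$. Thus $D\subset O_\eta$ for all small $\eta>0$, and

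$$f\le0\quad\text{near the origin}.\tag{4.4}$$

Suppose that $k$ is admissible. Then $\mathbb Z/k$ acts trivially on the null space of $x_k$. Therefore the $\nu_k$-dimensional manifold $Y=\{z^\pm=0\}$ consists of fixed points of $\mathbb Z/k$.

For $\xi\in Y$, the loop $\iota(\xi)$ is a rescaled $k$-fold iterate of a loop in $X$. Consequently $\tau(\xi)\ge ka$, with equality only if that loop is a minimum of $B|_X$. Comparing with (4.4), we see that $f$ vanishes near the origin. Near $y$, then, $Y$ consists of points $\pi[z,ka]$ with $z\in\mathrm{Sys}$. Conversely, by (2.2), every critical point near $y$ lies on $Y$.

The map $Y\to M$ sending $\pi[z,ka]$ to $z$ is smooth by (2.1) and the smoothness of $\iota$. Its inverse is given by finitely many Fourier coefficients of the trajectory through $z$, so it extends smoothly to a neighborhood of $x(0)$ in $M$. Hence, near $x(0)$, the set $\mathrm{Sys}$ is a submanifold of dimension $\nu_k=N(a)-1$.

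Its tangent space at $x(0)$ is contained in $\ker(\Phi(a)-I)\cap T_{x(0)}M$. This space has the same dimension, so the two coincide. This proves (D3) and completes the proof of Theorem D. $\square$

## References

[AK] A. Abbondandolo, J. Kang, Symplectic homology of convex domains and Clarke's duality, *Duke Math. J.* 171 (2022).

[Br1] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Br2] G. Bredon, *Topology and Geometry*, Springer, 1993.

[CGG1] E. Çineli, V. L. Ginzburg, B. Z. Gürel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

[CGG2] E. Çineli, V. L. Ginzburg, B. Z. Gürel, Filtered symplectic homology and closed Reeb orbits, arXiv:2606.13372.

[CGG3] E. Çineli, V. L. Ginzburg, B. Z. Gürel, On the Hofer–Zehnder conjecture for Reeb flows without symmetry, arXiv:2611.17542.

[Cl] F. Clarke, A classical variational principle for periodic Hamiltonian trajectories, *Proc. Amer. Math. Soc.* 76 (1979).

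[CM] D. Cristofaro-Gardiner, M. Mazzucchelli, The action spectrum characterizes closed contact 3-manifolds all of whose Reeb orbits are closed, *Comment. Math. Helv.* 95 (2020).

[Ek] I. Ekeland, *Convexity Methods in Hamiltonian Mechanics*, Springer, 1990.

[EH] I. Ekeland, H. Hofer, Convex Hamiltonian energy surfaces and their periodic trajectories, *Comm. Math. Phys.* 113 (1987).

[FR] E. Fadell, P. Rabinowitz, Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems, *Invent. Math.* 45 (1978).

[GG] V. L. Ginzburg, B. Z. Gürel, Lusternik–Schnirelmann theory and closed Reeb orbits, *Math. Z.* 295 (2020).

[GGM] V. L. Ginzburg, B. Z. Gürel, M. Mazzucchelli, On the spectral characterization of Besse and Zoll Reeb flows, *Ann. Inst. H. Poincaré C* 38 (2021).

[GS] V. L. Ginzburg, J. Shon, On the filtered symplectic homology of prequantization bundles, *Internat. J. Math.* 29 (2018).

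[GM] D. Gromoll, W. Meyer, On differentiable functions with isolated critical points, *Topology* 8 (1969).

[Ir] K. Irie, Symplectic homology of fiberwise convex sets and homology of loop spaces, *J. Symplectic Geom.* 20 (2022).

[Lo] Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.

[LZ] Y. Long, C. Zhu, Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$, *Ann. of Math.* 155 (2002).

[MR] M. Mazzucchelli, M. Radeschi, On the structure of Besse convex contact spheres, *Trans. Amer. Math. Soc.* 376 (2023).

[MS] M. Mazzucchelli, S. Suhr, A characterization of Zoll Riemannian metrics on the 2-sphere, *Bull. Lond. Math. Soc.* 50 (2018).

[Wa] A. W. Wadsley, Geodesic foliations by circles, *J. Differential Geom.* 10 (1975).
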